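\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\operatorname{\mathbf E}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\EA}{\overline{OPT}}

\title{Bayesian Combinatorial Auctions:\\ Market Expansion without Cross Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alaei's market expansion theorem combines single buyer mechanisms into a multi buyer mechanism and loses at most a $1/\sqrt{k+3}$ fraction of the objective when every item has $k$ units. It requires either cross monotonic benchmarks, or valuations that are additive over a public matroid; in the second case the outcome is only Bayesian incentive compatible. For revenue maximization with quasi-linear buyers we remove both requirements. Given $m$ items and independent buyers with arbitrary finite distributions over XOS valuations, we construct a dominant strategy mechanism whose expansion factor is at least
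\[
\max\Big\{\Omega\big((\log m)^{-1/(k+1)}\big),\ 1-O\big(\sqrt{\log\log m/k}\big)\Big\}.
\]
Against the ex ante benchmark this is optimal for all $k$ and $m$, up to the implied absolute constants, even for Bayesian mechanisms and multiples of matroid rank functions.

We also show that the ratio of Bayesian to dominant strategy revenue is unbounded for independent buyers, and find its exact order for public matroids. For item pricing, we disprove Alaei's conjecture on submodular buyers, prove that a constant factor is nevertheless attainable, and close the gaps left by Chawla et al.\ for XOS and subadditive buyers.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A seller who faces independent buyers could treat them one at a time if supply were not shared. The ex ante relaxation of Alaei \cite{A14} asks only that supply suffice in expectation, so that it splits into single buyer problems. His market expansion theorem rounds a solution of the relaxation to a feasible mechanism, and keeps a fraction $\gamma_k\ge 1-1/\sqrt{k+3}$ of its value when there are $k$ units of each item.

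That theorem is conditional. One version (pre-rounding) assumes that each single buyer benchmark has a budget balanced, cross monotonic cost sharing scheme. The other (post-rounding) assumes weighted matroid rank valuations, and gives Bayesian incentive compatibility (BIC) but not dominant strategy incentive compatibility (DSIC). We ask what can be guaranteed for revenue without these conditions. There are two obstacles.
\begin{enumerate}[(I)]
\item A buyer who finds some items sold out may switch to another entry of her menu. She may then pay less, and may use up items that were meant for others.
\item Values can be much larger than payments. Rare types who lose a small fraction of their value can therefore take most of the revenue with them.
\end{enumerate}

Our approach is as follows. We visit the buyers in random order. Each is offered her own menu at a discount, restricted to the items still on offer, and with surcharges that stop any entry from being oversold. This handles the first obstacle. A buyer may also pay a large fixed fee to have her missing items restored. If many buyers can afford the fee, or many have large values for their bundles, a simpler mechanism already earns enough. Otherwise only about $\log m$ scales of value matter, which handles the second obstacle. We then build markets in which each of these scales conceals a market with complementary items. They show that the resulting dependence on $m$ cannot be avoided.

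The main theorems are stated in \S\ref{sec:decompose}. The single buyer ingredient, the \emph{clearance problem}, is in \S\ref{sec:clear}, and the multi buyer mechanisms are in \S\ref{sec:generic}. In \S\ref{sec:other} we treat public matroids, subadditive buyers and item pricing. All hard markets are analyzed in \S\ref{sec:hard}.

\subsection{Related Work}

The rounding problem that underlies Alaei's theorem is well understood. Jiang, Ma and Zhang \cite{JMZ22} found its tight constant for adversarial order. For random order, Arnosti and Ma \cite{AM22}, together with Lee and Singla \cite{LS18}, give $1-e^{-k}k^k/k!$, which equals the correlation gap \cite{Y11}. For welfare, Alaei's factor extends to XOS buyers \cite{CDHW25}. None of these results removes the conditions for revenue.

When each buyer's values are independent across items, DSIC mechanisms earn a constant fraction of the BIC revenue, as shown by Yao \cite{Y15} for additive buyers and by Cai and Zhao \cite{CZ17} for XOS buyers. We assume no such independence. Small constant separations between BIC and DSIC revenue are known \cite{Y16}; we know of no earlier unbounded one for independent buyers.

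The closest work is by Chawla, Christou, Dang, Huang, Kehne and Rezvan \cite{CCD25}, following \cite{CRTT22}. They take $k=1$ and restrict the single buyer mechanisms to item pricings (or to buy-many mechanisms). For item pricing they prove a gap of $2$ for gross substitutes, at most $O(\log m)$ for subadditive valuations, and at least $\Omega(\sqrt{\log m})$ for XOS valuations. Our main theorem allows arbitrary single buyer mechanisms, whose revenue can exceed that of item pricing by an unbounded factor \cite{BCKW15,HN13}, and arbitrary $k$.

Several of our tools are borrowed. Matching types to surrogates is due to \cite{HKM11,BH11}. Discounting prices to make revenue robust is usually attributed to Nisan (see \cite{BBHM05}), and the two ideas were combined in \cite{DW12,RW15}. Lemma~\ref{lem:repair} is a variant in which one factor discounts both prices and supply. Pricing against item costs appears in \cite{CRTT22}, and random uniform prices in \cite{BBM08}. Geometric scales of types are used for lower bounds in \cite{BCKW15,HN13}, and Collina and Weinberg \cite{CW20} use differences of matroid rank functions to prove computational hardness.

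\section{Preliminaries}
\label{sec:prelim}

\paragraph{Model.}
There are $n$ buyers and $m$ items, with $k_j$ units of item $j$. Each buyer receives a bundle $S\subseteq[m]$. Throughout,
\[
k=\min_j k_j\ge1,\qquad \ell=\ln(16m),\qquad\text{so that }\ln\ell\ge1 .
\]
Buyer $i$ has finitely many types. Type $t$ has probability $f_i(t)>0$ and a monotone valuation $v_t$ with $v_t(\emptyset)=0$. The objective is expected revenue.

\paragraph{Assumptions.}
Types are independent across buyers, and buyers are risk neutral with quasi-linear utilities. Unless stated otherwise, valuations are \emph{XOS}, that is, maxima of nonnegative additive functions. This class contains all monotone submodular valuations, and so all weighted matroid rank functions. If a random set $A$ misses each item of $S$ with probability at most $\delta$, then the additive function that attains $v(S)$ shows that
\begin{equation}\label{eq:xos}
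\E[v(S)-v(S\cap A)]\le\delta\, v(S).
\end{equation}

\paragraph{Multi buyer problem.}
A mechanism may be randomized, but must never allocate more than $k_j$ units of item $j$. It is \emph{BIC} if, when the others are truthful, truthful reporting maximizes each type's expected utility and makes it nonnegative. It is \emph{DSIC} if the same holds for every fixed profile of the others' reports, with expectations over the mechanism's coins.

\paragraph{Single buyer problem.}
A single buyer mechanism $M_i$ gives type $t$ a random bundle $X_i(t)$ for a payment $p_i(t)$, and is incentive compatible and individually rational. We assume $p_i\ge0$: if the least payment is $-a<0$, every type has utility at least $a$, so all payments can be raised by $a$. We write $R_i$ for the revenue of $M_i$, and $x_{ij}$ for the probability that it allocates item $j$. The symbols $\E_i,\Pr_i$ refer to a pair $(t,S)$ with $t\sim f_i$ and $S\sim X_i(t)$.

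\paragraph{A tail bound.}
If $\E[\theta^W]\le e^{(\theta-1)\mu}$ for all $\theta\ge1$, then Chernoff's bound gives, for $a\ge\mu>0$,
\begin{equation}\label{eq:chernoff}
\Pr[W\ge a]\le\min\big\{(e\mu/a)^a,\ e^{-(a-\mu)^2/(2a)}\big\}.
\end{equation}

\section{Decomposition via the Ex ante Relaxation}
\label{sec:decompose}

\paragraph{Multi buyer benchmark.}
An \emph{ex ante solution} is a family $M_1,\dots,M_n$ with $\sum_i x_{ij}\le k_j$ for all $j$. Its revenue is $R=\sum_iR_i$, and $\EA$ denotes the largest such revenue. By \cite[\S3]{A14}, no BIC mechanism earns more than $\EA$. Moreover, $\alpha$-approximate single buyer mechanisms with concave benchmarks yield, through a convex program, an ex ante solution with $R\ge\alpha\,\EA$. Neither fact needs the conditions discussed in \S\ref{sec:intro}; only the rounding does.

\paragraph{Main result.}
Define
\[
\gamma_{k,m}=\max\Big\{\frac{\ell^{-1/(k+1)}}{400},\ \ 1-36\sqrt{\frac{\ln\ell}{k}}\Big\}.
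\]

\begin{theorem}[Market Expansion]\label{thm:main}
For XOS buyers, every ex ante solution with revenue $R$ can be converted into a DSIC mechanism with revenue at least $\gamma_{k,m}R$. In particular, $\alpha$-approximate single buyer mechanisms with concave benchmarks yield a DSIC mechanism that is a $\gamma_{k,m}\alpha$-approximation of the optimal BIC mechanism.
\end{theorem}

If the types and the lotteries $X_i(t)$ are listed explicitly, the conversion takes polynomial time and uses only value queries. For fixed $m$ the loss is $O(1/\sqrt k)$, as in \cite{A14}. We have not optimized the constants. Apart from them, both terms are best possible.

\begin{theorem}[Hardness of Market Expansion]\label{thm:hard}
There are absolute constants $c,C>0$ with the following property. For all $k,m\ge1$ there is a market with $k$ units of each of $m$ items, in which every valuation is a multiple of a matroid rank function, $\EA>0$, and no BIC mechanism earns more than
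\[
\min\Big\{C\ell^{-1/(k+1)},\ \ 1-c\min\big(1,\sqrt{\ln\ell/k}\big)\Big\}\cdot\EA .
\]
\end{theorem}

Thus no factor that depends only on $k$ holds against $\EA$. In these markets the matroid depends on the type, so the matroid in Alaei's post-rounding theorem must be understood to be public, as it is in his application.

\section{The Clearance Problem}
\label{sec:clear}

In this section there is one buyer, and we drop the index $i$. The seller has finitely many \emph{options}. Option $o$ is worth $w(t,o)$ to type $t$, has a base price $b_o\ge0$, and may be sold with probability at most $a_o$, its \emph{capacity}.

\begin{definition}[Clearance Sale]
Let $q$ be an optimal solution of
\[
\max\sum_{t,o}q_{to}\,(w(t,o)-b_o)\quad\text{subject to}\quad
\sum_oq_{to}\le f(t),\quad\sum_tq_{to}\le a_o,\quad q\ge0,
\]
and let $u_t,\mu_o\ge0$ be optimal dual variables. On report $t$, sell option $o$ at price $b_o+\mu_o$ with probability $q_{to}/f(t)$, and sell nothing with the remaining probability.
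\end{definition}

Duality gives $u_t\ge w(t,o)-b_o-\mu_o$, with equality when $q_{to}>0$. A type with $u_t>0$ always buys, and an option with $\mu_o>0$ is sold with probability exactly $a_o$. So type $t$ gets utility $u_t\ge0$ and no report gives more: the sale is incentive compatible and individually rational.

\begin{lemma}[Volume]\label{lem:volume}
Suppose each option $o$ has an owner $t(o)$ and a weight $g(o)$, the options owned by $t$ have total weight at most $f(t)$, and $a_o=\lambda g(o)$ with $\lambda>0$. Call $o$ \emph{attractive} if $w(t(o),o)>b_o$. The probability of a sale is at least $\frac{\lambda}{1+\lambda}$ times the total weight of the attractive options.
\end{lemma}
\begin{proof}
Let $Y$ be the probability of a sale. An attractive option has $u_{t(o)}>0$ or $\mu_o>0$. Options of the first kind have total weight at most $Y$, and those of the second kind at most $Y/\lambda$.
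\end{proof}

\begin{definition}[Repaired Mechanism]
Given a single buyer mechanism $M=(X,p)$, a set $A\subseteq[m]$, a fee $z>0$ and $\lambda\in[0,1)$, let $M[A,z,\lambda]$ be the following clearance sale. There is one option for each type $o$, with base price $\lambda p(o)$ and capacity $\lambda f(o)$. Option $o$ draws $S\sim X(o)$. If the reported type $t$ has $v_t(S)-v_t(S\cap A)>z$, it delivers $S$ and charges an additional $z$. Otherwise it delivers $S\cap A$. Thus
\[
w(t,o)=\E_{S\sim X(o)}\max\{v_t(S\cap A),\,v_t(S)-z\}.
\]
\end{definition}

The choice about the fee is optimal for the reported type, so incentive compatibility is preserved. Item $j$ is allocated with probability at most $\lambda x_j$. Call a type \emph{high} if $v_t([m])\ge z$; only high types receive items outside $A$. The \emph{damage} caused by $A$ is
\[
\Delta(A)=\E_{t\sim f,\,S\sim X(t)}\min\{z,\ v_t(S)-v_t(S\cap A)\}.
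\]

\begin{lemma}[Repair]\label{lem:repair}
If $M$ has revenue $R$, then the revenue of $M[A,z,\lambda]$ is nonnegative and at least $\lambda R-\frac{\lambda}{1-\lambda}\Delta(A)$.
\end{lemma}
\begin{proof}
Put $P=\sum_{t,o}q_{to}\,p(o)$ and $U=\sum_of(o)\mu_o$. The expected surcharge is $\sum_{t,o}q_{to}\mu_o=\lambda U$, so the revenue is at least $\lambda(P+U)\ge0$.

Let $\varepsilon_t=\E v_t(X(t))-w(t,t)$, so that $\sum_tf(t)\varepsilon_t=\Delta(A)$. Regard ``nothing'' as an option with $w=p=\mu=0$. If $t$ receives $o$ with positive probability, then
\begin{align*}
w(t,o)-\lambda p(o)-\mu_o&\ge w(t,t)-\lambda p(t)-\mu_t,\\
w(t,t)+\varepsilon_t-p(t)&\ge w(t,o)-p(o).
\end{align*}
The first line comes from duality. The second holds because $M$ is incentive compatible and individually rational and $w(t,o)\le\E v_t(X(o))$. Adding the two lines gives
\[
(1-\lambda)p(o)-\mu_o\ge(1-\lambda)p(t)-\mu_t-\varepsilon_t .
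\]
In expectation this reads $(1-\lambda)P-\lambda U\ge(1-\lambda)R-U-\Delta(A)$. Hence $P+U\ge R-\Delta(A)/(1-\lambda)$.
\end{proof}

\section{Generic Multi Buyer Mechanisms}
\label{sec:generic}

Fix an ex ante solution with revenue $R>0$. We use a revenue target $\Gamma>0$ and a reserve $\beta\in(0,k]$, both chosen later, and set
\[
z=\frac{8\Gamma}{\beta},\qquad G(y)=\sum_i\Pr_i[v_t(S)\ge y]\quad(y>0).
\]

\subsection{Flat Prices}

\begin{lemma}\label{lem:flat}
If either of the following conditions fails, some DSIC mechanism earns at least $\Gamma$.
\begin{enumerate}[(T1)]
\item $G(y)\le20\Gamma/y$ for all $y>0$.
\item The expected number of high buyers is at most $\beta/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (T1) fails at $y$. Visit the buyers in a fixed order. When buyer $i$ is reached, let $A$ be the set of items in stock, and hold a clearance sale with one option for each pair $(t,S)$ with $v_t(S)\ge y$. This option has owner $t$, weight $\Pr_i[(t,S)]$, capacity a quarter of its weight and base price $y/2$, and it delivers $S\cap A$. The mechanism is DSIC because $A$ does not depend on $i$'s report.

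At most $k_j/4$ units of item $j$ are sold in expectation, so $\Pr[j\notin A]\le1/4$. By \eqref{eq:xos} and Markov's inequality, each option is attractive with probability at least $1/2$. By Lemma~\ref{lem:volume} the revenue is at least $\frac y2\cdot\frac15\cdot\frac12G(y)\ge\Gamma$.

Suppose (T2) fails. Sell the bundle $[m]$ at price $z$ to the first $k$ high buyers. The number $H$ of high buyers is a sum of independent indicators, so $\E\min(H,k)\ge(1-1/e)\min(\E H,k)$ by \cite[\S6.3]{A14}. The revenue is thus at least $z\beta/8=\Gamma$.
\end{proof}

\subsection{Pre-Rounding with Repair}

\begin{definition}[Pre-Rounding with Repair]\label{def:mech}
Let $\lambda:(0,1)\to[0,1)$ be given.
\begin{enumerate}[(I)]
\item Give each buyer an independent uniform time $\tau_i\in(0,1)$, and let $\beta_i=(1-\tau_i)\beta$.
\item Visit the buyers in order of time. Let $W_{ij}$ be the number of buyers before $i$ whose tentative bundle contains $j$, and let $A_i=\{j:W_{ij}+\beta_i<k_j\}$. Run $M_i[A_i,z,\lambda(\tau_i)]$ to get a tentative bundle and payment for $i$.
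\item If more than $\beta_i$ buyers after $i$ report high types, \emph{cancel} $i$: she gets nothing and pays nothing. Otherwise her tentative outcome is final.
\end{enumerate}
\end{definition}

Define
\[
\kappa(\tau)=\max_i\Pr[i\text{ is cancelled}\mid\tau_i=\tau],\qquad
\Delta(\tau)=\sum_i\E[\Delta_i(A_i)\mid\tau_i=\tau].
\]

\begin{lemma}\label{lem:mech}
For any monotone valuations, this mechanism respects supply, is DSIC, and earns at least
\begin{equation}\label{eq:rev}
\int_0^1\Big(\lambda(\tau)(1-\kappa(\tau))R-\frac{\lambda(\tau)}{1-\lambda(\tau)}\Delta(\tau)\Big)\,d\tau .
\end{equation}
\end{lemma}
\begin{proof}
Consider the final recipients of item $j$, and let $i$ be the last of them with $j\in A_i$. At most $W_{ij}$ recipients precede her. Those who follow her are high, so there are at most $\beta_i$ of them. Hence there are fewer than $k_j$ recipients besides $i$. If there is no such $i$, all recipients are high, and the first is followed by fewer than $\beta\le k$ others.

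The set $A_i$ depends only on the reports of earlier buyers, and the cancellation of $i$ only on those of later buyers. So, given the times and the other buyers' reports and coins, buyer $i$ faces either nothing or a fixed single buyer mechanism. This gives DSIC. By Lemma~\ref{lem:repair}, her conditional expected payment is at least
$\lambda R_i\one[i\text{ is not cancelled}]-\frac\lambda{1-\lambda}\Delta_i(A_i)$, where $\lambda=\lambda(\tau_i)$. Take expectations and sum over $i$.
\end{proof}

We record two estimates, both conditional on $\tau_i=\tau$. Under (T2), the expected number of later high buyers is at most $\beta_i/4$. Markov's inequality and \eqref{eq:chernoff} give
\begin{equation}\label{eq:kappa}
\kappa(\tau)\le\min\{1/4,\ e^{-9(1-\tau)\beta/32}\}.
\end{equation}
Next, given all times and all earlier tentative outcomes, buyer $i'$ tentatively gets item $j$ with probability at most $x_{i'j}$. Each buyer precedes $i$ independently with probability $\tau$. Hence, for $\theta\ge1$,
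\begin{equation}\label{eq:mgf}
\E[\theta^{W_{ij}}]\le\prod_{i'\ne i}\big(1+(\theta-1)\tau x_{i'j}\big)\le\exp\Big((\theta-1)\tau\sum_{i'}x_{i'j}\Big).
\end{equation}
In particular, \eqref{eq:chernoff} applies to $W_{ij}$ with $\mu=\tau k_j$.

\begin{lemma}[Damage]\label{lem:damage}
Assume (T1), and let $0<\delta\le1/2$. If $\Pr[j\notin A_i\mid\tau_i=\tau]\le\delta^{k_j/k}$ for all $i,j$, then
\[
\Delta(\tau)\le80\,\Gamma\delta\ln\frac{6mk}{\beta\delta}.
\]
\end{lemma}
\begin{proof}
Give a nonempty bundle $S$ the class $r=\lfloor\min_{j\in S}k_j/k\rfloor\ge1$. By \eqref{eq:xos}, a fixed pair $(t,S)$ with $S$ of class $r$ satisfies
\[
\E_{A_i}\min\{z,\ v_t(S)-v_t(S\cap A_i)\}\le\min\{z,\ \delta^rv_t(S)\}.
\]
A bundle of class $r$ contains an item with $k_j<(r+1)k$. Therefore $\sum_i\Pr_i[S\text{ has class }r]\le(r+1)mk\le2^rmk$. So class $r$ contributes to $\Delta(\tau)$ at most
\[
\delta^r\int_0^{z/\delta^r}\min\Big\{2^rmk,\frac{20\Gamma}y\Big\}dy
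\le20\Gamma\delta^r\Big(1+\ln\frac{2^rmk}{\beta\delta^r}\Big)
\le20\Gamma\,r\delta^r\ln\frac{6mk}{\beta\delta},
\]
where we used $z=8\Gamma/\beta$ and $mk\ge\beta$. Finally, $\sum_{r\ge1}r\delta^r\le4\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the two bounds separately. In each case $\Gamma$ is at least the claimed revenue, so by Lemma~\ref{lem:flat} we may assume (T1) and (T2).

\emph{First bound.} Let $\theta=\ell^{-1/(k+1)}$, $\Gamma=\theta R/400$ and $\beta=1$. Let $\lambda(\tau)=1/2$ for $\tau\le\theta/(2e)$, and $\lambda(\tau)=0$ afterwards. Here $j\notin A_i$ means $W_{ij}\ge k_j$, which has probability at most $(e\tau)^{k_j}$. So for $\tau\le\theta/(2e)$, Lemma~\ref{lem:damage} applies with $\delta=(\theta/2)^k$. Since $\ln(6mk/\delta)\le(k+2)\ell$ and $\theta^k\ell=1/\theta$,
\[
\Delta(\tau)\le80(k+2)2^{-k}\,\Gamma/\theta\le120\,\Gamma/\theta=0.3R .
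\]
By \eqref{eq:rev} and \eqref{eq:kappa}, the revenue is at least $\frac\theta{2e}(\frac38-0.3)R\ge\Gamma$.

\emph{Second bound.} Let $\Gamma=R$ and $\beta=k/2$. Now $j\notin A_i$ implies $W_{ij}\ge(1+\tau)k_j/2$. By \eqref{eq:chernoff} this has probability at most $\delta^{k_j/k}$, where $\delta=e^{-(1-\tau)^2k/8}$. Put
\[
\eta(\tau)=\min\{1,\ 9\sqrt\ell\,\delta^{1/4}\},\qquad\lambda=1-\eta .
\]
If $\eta<1$ then $\delta\le1/2$. Since $\ln(12m/\delta)\le\ell+\ln(1/\delta)\le\ell/\sqrt\delta$, Lemma~\ref{lem:damage} gives $\Delta(\tau)\le80R\ell\sqrt\delta\le\eta^2R$. So the integrand of \eqref{eq:rev} is at least $(1-2\eta-\kappa)R$. This is also true when $\eta=1$.

Let $u_0=\sqrt{32\ln(9\sqrt\ell)/k}\le9.3\sqrt{\ln\ell/k}$. For $u\ge u_0$ we have $\eta(1-u)\le e^{-k(u-u_0)^2/32}$, so $\int_0^1\eta\le u_0+\sqrt{8\pi/k}$. By \eqref{eq:kappa}, $\int_0^1\kappa\le64/(9k)$. Together these give $\int_0^1(2\eta+\kappa)\le36\sqrt{\ln\ell/k}$.

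As for running time, (T1) only needs to be tested at the listed values $v_t(S)$, and each mechanism solves at most one transportation problem per buyer.
\end{proof}

\section{Other Valuations and Mechanism Spaces}
\label{sec:other}

In this section every item has exactly $k$ units. Table~\ref{tab} summarizes the results. The hardness parts of the theorems are proved in \S\ref{sec:hard}.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|c|c|}
\hline
Valuations & Space of mechanisms & Factor & Ref\\\hline
matroid rank, submodular or XOS & DSIC or BIC & $\Theta((\log m)^{-1/(k+1)})$ & \S\ref{sec:decompose}\\
weighted rank of a public matroid & DSIC & $\Theta(\log\log\log m/\log\log m)$ & \S\ref{sec:public}\\
subadditive & DSIC or BIC & $\Theta(1/\log m)$ & \S\ref{sec:subadd}\\
submodular & item pricing & at least $4/27$ & \S\ref{sec:ip}\\
XOS & item pricing & $\Theta((\log m)^{-1/(k+1)})$ & \S\ref{sec:ip}\\
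subadditive, $k=1$ & item pricing & $\Theta(1/\log m)$ & \S\ref{sec:ip}, \cite{CCD25}\\\hline
\end{tabular}
\caption{The worst case fraction of the ex ante revenue that can be earned, for fixed $k$ and $m\to\infty$. In the last three rows the ex ante solution also consists of item pricings.}\label{tab}
\end{table}

\subsection{Public Matroids}\label{sec:public}

Suppose each buyer has a publicly known matroid, and her valuation is its weighted rank function with private weights. Alaei's post-rounding gives a BIC mechanism that earns at least $\EA/2$. The next theorem shows that DSIC mechanisms cannot come within a constant factor of this.

\begin{theorem}\label{thm:public}
Fix $k$. For public matroids, the largest ratio of optimal BIC revenue (or of $\EA$) to optimal DSIC revenue is $\Theta(\log\log m/\log\log\log m)$. The lower bound holds for uniform matroids, that is, for additive buyers with a public demand constraint.
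\end{theorem}
\begin{proof}[Proof of the upper bound]
Take an ex ante solution with revenue $R$, and pretend that each item has $Kk$ units, for an integer $K\ge6$. In this market use $\Gamma=R$, $\beta=1$ and $\lambda\equiv1/2$. By \eqref{eq:mgf}, $\Pr[j\notin A_i\mid\tau_i]\le\delta:=(e/K)^{Kk}$, and $Kk\le1/\delta$. Under (T1), Lemma~\ref{lem:damage} gives $\Delta(\tau)\le160R\ell\sqrt\delta$. This is at most $R/8$ for some $K=O(\ln\ell/\ln\ln\ell)$. So Lemmas~\ref{lem:flat} and~\ref{lem:mech} give a DSIC mechanism for the pretend market that earns at least $R/4$.

Replace each allocated bundle by an independent subset of maximum reported weight. Truthful utilities are unchanged and no other utility increases. Split the holders of each item into $K$ groups of size at most $k$, give the item to a uniformly random group, and divide all payments by $K$. Every type is additive on independent sets, so the expected utility of every report is divided by exactly $K$. The result is feasible and DSIC, and earns at least $R/(4K)$.
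\end{proof}

\subsection{Subadditive Buyers}\label{sec:subadd}

\begin{theorem}\label{thm:subadd}
For subadditive buyers, some DSIC mechanism earns $\Omega(\EA/\ln(emk))$. For each fixed $k$ there are subadditive markets in which every BIC mechanism earns $O(\EA/\log m)$.
\end{theorem}
\begin{proof}
See Appendix~\ref{sec:proofs} and \S\ref{sec:hard}.
\end{proof}

\subsection{Item Pricing}\label{sec:ip}

An \emph{item pricing} of $A\subseteq[m]$ posts random nonnegative prices, independent of the type, and the buyer takes a utility maximizing subset of $A$. Ties are broken as the seller prescribes. A \emph{sequential item pricing} offers each buyer in turn an item pricing of items in stock. For a vector $p$ we write $p(S)=\sum_{j\in S}p_j$.

Alaei \cite[\S5.1]{A14} conjectured that his cost sharing condition holds for item pricing revenue whenever valuations are submodular. Let $R(A)$ be the optimal item pricing revenue from the items in $A$. The condition requires shares $\xi(j,A)$, for $j\in A$, that sum to $R(A)$ and do not increase as $A$ grows.

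\begin{proposition}
Such shares need not exist, even for four items and one known coverage valuation.
\end{proposition}
\begin{proof}
Let items $1,2$ be the rows and $3,4$ the columns of a $2\times2$ grid, and let $v(S)$ count the covered cells. If $S$ is bought, then $p_j\le v(S)-v(S\setminus\{j\})$ for $j\in S$. These marginal values sum to $4$ for $S=\{1,2\}$ and $S=\{3,4\}$, and to at most $2$ otherwise. Offering only rows, or only columns, at price $2$ then shows that $R(A)=2\max\{|A\cap\{1,2\}|,|A\cap\{3,4\}|\}$.

In $\{1,2,3\}$, the shares of $2$ and $3$ sum to at most $R(\{2,3\})=2$. Hence $\xi(1,\{1,3\})\ge\xi(1,\{1,2,3\})\ge2$. By symmetry $\xi(3,\{1,3\})\ge2$, which contradicts $R(\{1,3\})=2$.
\end{proof}

The conjecture would have given an expansion factor independent of $m$. That much is true.

\begin{theorem}\label{thm:ip}
Consider ex ante solutions that consist of item pricings, and let $R$ denote their revenue.
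\begin{enumerate}[(a)]
\item For submodular buyers, in any order, a sequential item pricing earns at least $\frac4{27}R$.
\item For XOS buyers, a sequential item pricing earns $\Omega(\ell^{-1/(k+1)}R)$. In some markets every BIC mechanism earns $O(\ell^{-1/(k+1)}R)$.
\item For each fixed $k$, in some subadditive markets every BIC mechanism earns $O(R/\log m)$.
\end{enumerate}
\end{theorem}

For $k=1$, parts (a) and (b) improve the $O(\log m)$ gap of \cite{CCD25} to $27/4$ and $O(\sqrt{\log m})$ respectively. Part (c) shows that their bound is tight for subadditive buyers. In the proofs, the \emph{profit} of a pricing under item costs $c$ is its revenue minus the expected cost of the items sold.

\begin{lemma}\label{lem:cost}
Fix a buyer, a set $A$, a vector $\bar x\ge0$ and a number $r_0$. Suppose that for all costs $c\ge0$ some item pricing of $A$ has profit at least $r_0-c\cdot\bar x$. Then some item pricing of $A$ earns at least $r_0$ and sells each item $j$ with probability at most $\bar x_j$.
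\end{lemma}
\begin{proof}
The pairs $(r,x)$ of revenue and sale probabilities of item pricings of $A$ form a convex set. It is compact, because prices can be capped above the largest value and ties may be broken freely. By the minimax theorem, $\max_{(r,x)}\inf_{c\ge0}\,(r+c\cdot(\bar x-x))\ge r_0$. A maximizer has $x\le\bar x$ and $r\ge r_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip}(a)]
Let $A$ be the items in stock when buyer $i$ arrives, and fix costs $c$. Draw $p$ from her pricing and post $c+p/3$ on $A$. Suppose that valuation $v$ buys $S$ from $[m]$ at prices $p$, and buys $S'\subseteq A$ at the new prices. With $T=S\cap A$,
\[
p(T)-p(S')\le v(S)-v\big(S'\cup(S\setminus A)\big)\le v(S'\cup T)-v(S')\le c(T)+p(T)/3 .
\]
The first step is the optimality of $S$. The second uses $v(S)\le v(S\cup S')$ and submodularity. The third is the optimality of $S'$. So the profit $p(S')/3$ is at least $\frac29p(S\cap A)-\frac13c(S)$.

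Lemma~\ref{lem:cost} now gives a pricing of $A$ that earns at least $\frac29\E\,p(S\cap A)$ and sells item $j$ with probability at most $x_{ij}/3$. Use this pricing for every buyer. By Markov's inequality, each item is in stock for each buyer with probability at least $2/3$. The revenue is at least $\frac29\cdot\frac23R$.
\end{proof}

The positive part of (b) is proved in Appendix~\ref{sec:proofs}.

\section{Analysis of the Hard Markets}
\label{sec:hard}

We proceed in four parts. We start from a packing gadget, stack copies of it at geometrically growing values, and then bound the BIC and the DSIC revenue.

\paragraph{Part 1: the gadget.}
Let $2\le s<N$. An \emph{$(N,s)$-gadget} has $N$ \emph{roles}, and one item for each set of $s$ roles. The \emph{bundle} of a role consists of the $d=\binom{N-1}{s-1}=\frac sN\binom Ns$ items whose sets contain it. Every item has $k$ units.

We use the following estimate. If $W$ is a sum of independent symmetric variables in $[-1,1]$, with variance $V\ge1$, then $\E W^4\le V+3V^2\le4V^2$. H\"older's inequality gives
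\begin{equation}\label{eq:moment}
\E|W|\ge V^{3/2}/(\E W^4)^{1/2}\ge\sqrt V/2 .
\end{equation}

\begin{lemma}\label{lem:gadget}
Let $Z_1,\dots,Z_N$ be i.i.d.\ binomial variables with mean $k/s$ and success probability at most $1/2$. Let $0\le Y_a\le Z_a$ be random variables, any $s$ of which sum to at most $k$. Then $\E\sum_aY_a\le\rho\,\E\sum_aZ_a$, where we may take
\begin{enumerate}[(a)]
\item $\rho=s/N$, if $s=k+1$ and the $Y_a$ are integers;
\item $\rho=1-\frac18\sqrt{s/k}$, if $N=2s$ and $s\le k$;
\item $\rho=s/N+k/s$, always.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $\E\sum_aZ_a=Nk/s$. In (a), if $\sum_aY_a>k$ then the $k+1$ largest terms already sum to more than $k$; so $\sum_aY_a\le k$. In (b), pair up the roles, and apply the constraint to the role with the larger $Z_a$ in each pair. This gives
\[
\E\sum_aY_a\le k+s\E\min(Z_1,Z_2)=2k-\tfrac s2\E|Z_1-Z_2|\le2k-\tfrac14\sqrt{ks}
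\]
by \eqref{eq:moment}, since $Z_1-Z_2$ has variance at least $k/s\ge1$. In (c), split the roles with $Z_a>0$ into groups of size at most $s$ to get $\sum_aY_a\le k(1+\sum_aZ_a/s)$.
\end{proof}

\paragraph{Part 2: the tower.}
Fix $L\ge1$ and $\sigma\in\{0,1\}$. There are \emph{levels} $h=0,\dots,L$. Let $\nu_h=2^{-h-1}$ for $h<L$, and $\nu_L=2^{-L}$. Level $h$ consists of $2^L\nu_h$ gadgets, and all gadgets are disjoint. To the bundle of each role of level $h$ we add $\sigma h$ new items of its own. The number of items is at most
\begin{equation}\label{eq:items}
2^L\Big(\binom Ns+\sigma NL\Big).
\end{equation}
Further items may be added to make the total exactly $m$; this affects none of the arguments.

There are $n=2^LNk$ buyers. For each level $h$, divide them evenly among the roles of that level, so that each role has $k/\nu_h$ buyers. Let $S_{ih}$ be the bundle of buyer $i$'s role at level $h$. For fixed $i$ these bundles are disjoint, and $|S_{ih}|=d+\sigma h$.

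Buyer $i$ has level $h$ with probability $\nu_h/s$, and has the zero valuation with probability $1-1/s$. Her level is thus at least $h$ with probability $2^{-h}/s$. At level $h$ her valuation is $2^hr_{ih}$, where
\[
r_{ih}(X)=\min\big\{D,\ |X|-\#\{h'<h:S_{ih'}\subseteq X\}\big\},\qquad D=d+\sigma L .
\]
This is the rank function of a truncated partition matroid. It satisfies
\begin{equation}\label{eq:diff}
0\le r_{ih}\le D,\qquad r_{ih}(X)-r_{i,h+1}(X)\le\one[S_{ih}\subseteq X].
\end{equation}

A role of level $h$ has, in expectation, $k/s$ buyers whose level is $h$. So giving $S_{ih}$ to buyer $i$ when her level is $h$ respects supply ex ante. Since $r_{ih}(S_{ih'})=d+\sigma h'-\one[h'<h]$, the following prices $p_h$ for $S_{ih}$ implement this allocation.
\begin{itemize}
\item If $\sigma=0$, let $p_h=2^h$. A lower bundle loses value $2^h$ and saves less than $2^h$. A higher bundle costs more and adds no value. Utilities are nonnegative. Hence $\EA\ge nL/(2s)$.
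\item If $\sigma=1$, let $p_h=d+2^{h+2}-4$. Moving down $a\ge1$ levels loses value $2^h(a+1)$ and saves $2^h(4-2^{2-a})$, which is no more. Moving up $a$ levels gains $2^ha$ and costs $2^{h+2}(2^a-1)$. The bundle $S_{i0}$ gives every level nonnegative utility, as $d\ge2$. Since $p_h-p_{h-1}=2^{h+1}$, we get $\EA\ge n(d+2L)/s$.
\end{itemize}

\paragraph{Part 3: Bayesian mechanisms.}

\begin{lemma}\label{lem:tower}
Suppose case (a) or (b) of Lemma~\ref{lem:gadget} applies to $(N,s)$. For any valuations $2^hr_{ih}$ that satisfy \eqref{eq:diff}, every BIC mechanism earns at most $n(D+\rho L)/s$.
\end{lemma}
\begin{proof}
Fix buyer $i$. Conditional on her level being $h$, let $X_h$ be her bundle and $P_h$ her expected payment. Put $V_h=\E r_{ih}(X_h)$ and $\pi_{ih}=\Pr[S_{ih}\subseteq X_h]$. The zero type pays at most $0$, and $P_0\le V_0$. Level $h+1$ does not gain by reporting $h$, so by \eqref{eq:diff},
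\begin{equation}\label{eq:step}
P_{h+1}-P_h\le2^{h+1}\big(V_{h+1}-\E r_{i,h+1}(X_h)\big)\le2^{h+1}(V_{h+1}-V_h+\pi_{ih}).
\end{equation}
Her expected payment is therefore at most
\[
\frac1s\Big(P_0+\sum_{h<L}2^{-h-1}(P_{h+1}-P_h)\Big)\le\frac1s\Big(D+\sum_{h<L}\pi_{ih}\Big).
\]
In a gadget of level $h$, let $Z_a$ count the buyers of role $a$ whose level is $h$, and let $Y_a$ count those among them who receive the whole bundle of the role. The supply constraints give the hypothesis of Lemma~\ref{lem:gadget}. Summing its conclusion over the gadgets of level $h$ yields $\sum_i\pi_{ih}\le\rho n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
It suffices to give a market for each of the two bounds.

For the first, take an integer $g\ge2$, and let $\sigma=0$, $s=k+1$, $N=gs$ and $L=\binom Ns=gd\le(eg)^{k+1}$. By Lemma~\ref{lem:tower}, the BIC revenue is at most $2(d/L+\rho)\EA=(4/g)\EA$. By \eqref{eq:items} there are at most $4^L$ items, so we can take $g=\lfloor(\log_4m)^{1/(k+1)}/e\rfloor$. If this is less than $2$, then $\ell^{1/(k+1)}=O(1)$ and the bound is trivial.

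For the second, suppose $k\ge2$ and $m\ge8^{16}$. Let $\sigma=1$, $s=\min\{k,\lfloor\log_4\log_8m\rfloor\}\ge2$, $N=2s$ and $L=d$. As $s\le d\le4^s$, the number of items is at most $2^d(2d+2sd)\le8^d\le m$. The BIC revenue is at most
\[
\frac{d+L+\rho L}{d+2L}\,\EA=\Big(1-\frac1{24}\sqrt{s/k}\Big)\EA ,
\]
and $s=\Omega(\min\{k,\ln\ell\})$.

If $k=1$ or $m<8^{16}$, a loss of order $1/\sqrt k$ suffices. Take $2k$ buyers, each of whom values item $1$ at $1$ with probability $1/2$ and values nothing else. Then $\EA=k$. If $Z$ counts the interested buyers, the revenue is at most $\E\min(Z,k)=k-\frac12\E|Z-k|\le k-\sqrt k/8$, by \eqref{eq:moment}.
\end{proof}

\begin{proof}[Proof of the hardness parts of Theorems~\ref{thm:subadd} and~\ref{thm:ip}]
Take $\sigma=0$, $s=k+1$ and $N=gs$, and replace the rank functions by
\[
r_{ih}(X)=(D-1)\one[X\ne\emptyset]+\one[S_{ih}\subseteq X],\qquad D\in\{2,d\}.
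\]
These satisfy \eqref{eq:diff}. Offer buyer $i$ only the items of the bundles $S_{ih}$, each item of $S_{ih}$ at price $2^h/d$. At level $h$ she buys exactly $S_{ih}$. This is an ex ante solution of item pricings with $R\ge nL/(2s)$, so the BIC revenue is at most $2(D/L+1/g)R$.

If $D=d$, then $r_{ih}(X)=\max\{d-1,|X\cap S_{ih}|\}$ for nonempty $X$, which is XOS. The parameters in the first bound of Theorem~\ref{thm:hard} then give Theorem~\ref{thm:ip}(b). If $D=2$, then $r_{ih}$ is subadditive. Take $L=g$. The ratio is at most $6/g$ and there are at most $2^g(eg)^{k+1}$ items, so $g=\Omega(\log m)$ is possible for fixed $k$.
\end{proof}

\paragraph{Part 4: dominant strategy mechanisms.}
A DSIC mechanism is truthful for each profile of the other buyers. This lets us choose, for each profile, which incentive constraints to use.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:public}]
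Let $\sigma=0$. Take $J$ disjoint copies of the items of the tower, and $n=2^LNkJ$ buyers, again divided evenly among the roles of each level. Write $S^c_{ih}$ for the $c$-th copy of $S_{ih}$. Levels are distributed as before. A type $t$ of level $h$ also has a uniformly random copy $c\in[J]$, and one uniformly random \emph{marked} item in $S^{c'}_{ih'}$ for each $h'<h$ and $c'\in[J]$. All these choices are independent. Let $U_t$ consist of $S^c_{ih}$ and the unmarked items of all $S^{c'}_{ih'}$ with $h'<h$. The valuation is $2^hr_t$, where
\[
r_t(X)=\min\{d,\ |X\cap U_t|\}.
\]
This is a weighted rank function of the uniform matroid of rank $d$. Offer each $S^c_{ih}$ at price $2^h$. The function $r_t$ equals $d$ on the type's own bundle, $d-1$ on lower bundles and $0$ on the rest. So, as before, $\EA\ge nL/(2s)$.

Fix a DSIC mechanism, a buyer $i$ and the types of the others. Let $X(t)$ be her random bundle. For $t$ of level $h$ and copy $c$, let
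\[
\phi_i(t)=\min_{j\in S^c_{ih}}\Pr[j\in X(t)].
\]
Let $P_h$, $V_h$ and $\pi_{ih}$ be the means, over types of level $h$, of the payment, of $r_t(X(t))$ and of $\phi_i(t)$.

We couple a type $t$ of level $h$ with a type $t'$ of level $h+1$. Draw $t'$, and let $\omega$ be its marks below level $h$. For each copy $c$, let $j_c$ be the first item that attains the minimum in $\phi_i(h,c,\omega)$. Call $c$ \emph{good} if $t'$ marks $j_c$. Choose $c$ uniformly among the good copies, or among all copies if none is good, and put $t=(h,c,\omega)$. Given $\omega$, the copies are good independently with probability $1/d$. Hence $c$ is uniform, $t$ has the right distribution, and $c$ is good except with probability at most $e^{-J/d}$.

The only item of $U_t\setminus U_{t'}$ is the mark of $t'$ in $S^c_{ih}$. Therefore
\[
\E[r_t(X(t))-r_{t'}(X(t))]\le\pi_{ih}+e^{-J/d}.
\]
Since $t'$ does not gain by reporting $t$, inequality \eqref{eq:step} holds with $\pi_{ih}+e^{-J/d}$ in place of $\pi_{ih}$.

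Now average over the other buyers' types. In a gadget of level $h$ and copy $c$, let $Z_a$ count the buyers of role $a$ who have that level and copy, and let $Y_a$ be the sum of their $\phi_i$. Supply is respected at every type profile, so Lemma~\ref{lem:gadget}(c) applies. As in Lemma~\ref{lem:tower}, the revenue is at most
\[
\frac ns\Big(d+L\big(s/N+k/s+e^{-J/d}\big)\Big).
\]
Take $s=gk$, $N=g^2k$ and $L=J=\binom Ns=gd\le(eg)^{gk}$. The revenue is then at most $(8/g)\EA$, and there are $L^22^L\le8^L$ items. For fixed $k$ we can thus take $g=\Omega(\log\log m/\log\log\log m)$. Post-rounding earns at least $\EA/2$ in this market, which completes the proof.
\end{proof}

\section{Conclusion}

\begin{itemize}
\item \textbf{Market size.} For XOS buyers, the worst case loss against the ex ante relaxation vanishes exactly when $k/\ln\ell\to\infty$. The factor is bounded away from zero exactly when $k=\Omega(\ln\ell)$. The number of buyers plays no role, but the number of items does.
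\item \textbf{Incentives.} Against the ex ante benchmark, BIC and DSIC mechanisms have worst cases of the same order for XOS buyers. They separate for public matroids.
\item \textbf{Limitations.} Where its conditions hold, Alaei's theorem has a better factor than Theorem~\ref{thm:main}, and it allows budgets and other objectives, which we do not treat. We also leave open whether the factor for item pricing with submodular buyers tends to $1$ as $k\to\infty$, uniformly in $m$.
\end{itemize}

\appendix
\section{Missing Proofs}
\label{sec:proofs}

\begin{proof}[Proof of the positive part of Theorem~\ref{thm:subadd}]
We use the following consequence of \cite[Theorem 1.1]{KMRS26}, which builds on work of Correa and Cristi. Suppose that buyers with independent, finitely supported, monotone subadditive valuations arrive in a fixed order, and that there is one unit of each good. Then some online algorithm attains at least $1/5$ of the expected welfare of any allocation rule that uses each good at most once in expectation.

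Fix $y>0$. We first earn $yG(y)/200$. Regard the units as distinct goods. A \emph{surrogate} for buyer $i$ is a triple $o=(t,S,\hat S)$, where $(t,S)$ is drawn as in $\Pr_i$ and $\hat S$ contains one uniformly random unit of each item of $S$. Its valuation is $\hat v_o(Y)=\min\{1,v_t(Y\cap\hat S)/y\}$ if $v_t(S)\ge y$, and zero otherwise. Giving each surrogate $\hat S$ has expected welfare $G(y)$. So some online algorithm attains $G(y)/5$ on the surrogates. We may assume that it is deterministic and allocates only subsets of $\hat S$.

Visit the real buyers in order. For buyer $i$, hold a clearance sale whose options are her surrogates. Option $o$ has owner $t$, base price $y/10$, and weight and capacity equal to its probability. It delivers the set $Y_o$ that the algorithm would now give to $o$. Then feed the purchased option to the algorithm. If there is no purchase, feed it an option drawn in proportion to unsold capacity. The input of the algorithm thus has the right distribution, independently of the past, and the mechanism is feasible and DSIC.

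Options with $\hat v_o(Y_o)\le1/10$ contribute at most $G(y)/10$ to the welfare. All others are attractive and have $\hat v_o\le1$, so their expected total weight is at least $G(y)/10$. By Lemma~\ref{lem:volume}, the revenue is at least $yG(y)/200$.

Now take an optimal ex ante solution, and let $\Gamma=R/(1600\ln(emk))$, $\beta=1$ and $\lambda\equiv1/2$. By the above we may assume that $G(y)\le200\Gamma/y$ for all $y$. We may also assume (T2), since that part of Lemma~\ref{lem:flat} does not use \eqref{eq:xos}. As $G\le mk$,
\[
\Delta(\tau)\le\int_0^zG(y)\,dy\le200\Gamma\ln(emk)=R/8 .
\]
By Lemma~\ref{lem:mech} and \eqref{eq:kappa}, the revenue is at least $R/4\ge\Gamma$.
\end{proof}

\begin{proof}[Proof of the positive part of Theorem~\ref{thm:ip}(b)]
Assume $R>0$. Here $\E_i$ refers to buyer $i$'s valuation $v$, her random prices $p$ and her purchase $S$. Given $A$ and costs $c$, post $c+p/2$ on $A$, and let $S'$ be the new purchase. Add the inequalities
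\[
v(S')-c(S')-\tfrac12p(S')\ge v(S\cap A)-c(S)-\tfrac12p(S),\qquad v(S)-p(S)\ge v(S')-p(S').
\]
This shows that the profit $p(S')/2$ is at least $p(S)/2-c(S)-(v(S)-v(S\cap A))$. It is also nonnegative. By Lemma~\ref{lem:cost}, for any set $F$ of types, some pricing of $A$ sells each item $j$ with probability at most $\Pr_i[F,\ j\in S]$ and earns at least
\begin{equation}\label{eq:ip}
\E_i\Big[\one_F\cdot\big(\tfrac12p(S)-v(S)+v(S\cap A)\big)\Big].
\end{equation}

Call a type \emph{large} if it values some single item at $y_1=4mR$ or more, and \emph{small} otherwise. If the expected number of large buyers is at least $1/(2m)$, pricing every item at $y_1$ earns at least $y_1(1-e^{-1/(2m)})\ge R$. So assume that it is smaller.

Suppose large types pay at least $R/2$ in the ex ante solution. Use the pricings \eqref{eq:ip} with $A=[m]$ and $F$ the large types, and stop after the first sale. The sale probabilities sum to at most $1/2$, so the revenue is at least $R/8$.

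Otherwise small types pay at least $R/2$, and so $V:=\sum_i\E_i[\one_{\rm small}\,v(S)]\ge R/2$. We give two sequential pricings.

For the first, let $y_0=R/(16mk)$ and $\Lambda=\ln(y_1/y_0)=\ln(64m^2k)\ge4$. Given costs $c$, post $c_j+y$ on each $j\in A$, where $y$ has density $1/(y\Lambda)$ on $[y_0,y_1]$. Let $u(y)$ be the buyer's utility. The profit is $-yu'(y)$ almost everywhere, and $u(y_1)=0$ for a small type. So a small type yields expected profit
\[
u(y_0)/\Lambda\ge\big(v(S\cap A)-c(S)-y_0|S|\big)/\Lambda ,
\]
and the other types yield nonnegative profit. Apply Lemma~\ref{lem:cost} with $\bar x=x_i/\Lambda$ to each buyer in turn, with $A$ the items in stock. Each item is then in stock with probability at least $3/4$. By \eqref{eq:xos}, the revenue is at least $(3V/4-R/16)/\Lambda\ge V/(2\Lambda)$.

For the second, define $\tau$ by $(e\tau)^k=R/(8V)$. Admit each buyer independently with probability $\tau$, and offer her the pricing \eqref{eq:ip}, with $A$ the items in stock and $F$ the small types. As in \eqref{eq:mgf} and \eqref{eq:chernoff}, each item is out of stock with probability at most $(e\tau)^k$. By \eqref{eq:xos}, the revenue is at least $\tau(R/4-(e\tau)^kV)=\tau R/8$.

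Let $\theta=\Lambda^{-1/(k+1)}$. If $V\ge R\theta^{-k}$, the first pricing earns at least $\theta R/2$. Otherwise $\tau\ge\theta/(8e)$, and the second earns at least $\theta R/(64e)$. Finally, $\Lambda\le2k\ell$ gives $\theta\ge\ell^{-1/(k+1)}/2$.
\end{proof}

\end{document}
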